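\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\newtheorem*{Mheo}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem*{Claim}{Claim}
\def\htop{\mathsf{h_{top}}}
\def\Id{\mathsf{Id}}
\def\Diff{\mathrm{Diff}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\m{\mathfrak{m}}
\def\D{\mathcal{D}}
\newcommand{\step}[1]{\medskip\noindent\textit{\textsf{#1}}}

\begin{document}

\title{Minimal smooth diffeomorphisms with positive entropy in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed connected manifold of dimension at least three with a locally free circle action, for instance $\mathbb S^3$ or $\T^3$, carries a minimal $C^\infty$ diffeomorphism with positive topological entropy. This settles the dimension left undecided by Katok's theorem on surfaces and Herman's four-dimensional example. The proof combines approximation by conjugation with a fibered version of the total renormalization theorem of Berger, Gourmelon and Helfter.
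\end{abstract}

\maketitle

\section{Introduction}

This paper is about the invariant sets that positive entropy forces on a smooth dynamical system. On surfaces the situation is well understood. A.~Katok \cite{Kat} proved that a $C^{1+\alpha}$ surface diffeomorphism with positive topological entropy has horseshoes, hence periodic points. In the $C^\infty$ case D.~Burguet \cite{Bur} showed that the saddles with Lyapunov exponents away from zero grow at the rate of the entropy and equidistribute towards measures of maximal entropy. Finer asymptotics are now available \cite{LT}.

In higher dimension one may remove all periodic points by taking a product with an irrational rotation. Katok's theory is still visible in such a product, because the periodic orbits survive as invariant circles. The basic question is therefore whether entropy forces any proper compact invariant set at all. In other words, can a smooth diffeomorphism with positive entropy be \emph{minimal}, that is, have all its orbits dense? M.~Herman \cite{Her} showed in 1981 that this happens in dimension four. To our knowledge the case of dimension three has been open since then. We answer it as follows.

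\begin{Mheo}
Let $M$ be a closed connected manifold with $\dim M\geq 3$, endowed with a smooth locally free action $(R_t)_{t\in\R/\Z}$ of the circle. Then there is a minimal $C^\infty$ diffeomorphism $f$ of $M$, isotopic to the identity, with
$$\htop(f)>0.$$
Moreover one may require either of the following properties:
\begin{itemize}
\item $\htop(f)$ is larger than any given number,
\item $f$ lies in any given $C^\infty$ neighborhood of any $R_t$, for instance of the identity.
\end{itemize}
\end{Mheo}

The theorem applies to $\mathbb S^3$, to $\T^3$, to the product of a circle with any closed connected surface, and to all odd-dimensional spheres of higher dimension. The following comments relate it to earlier work.

\step{i. Herman's example.} It is a real analytic skew product over a rotation, whose fiber is a compact quotient of $SL_2(\R)$. Its entropy comes from the action of this group on the fiber, which contains the geodesic flow. Flows on surfaces have zero entropy \cite{You}, so this mechanism is not available with a two-dimensional fiber.

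\step{ii. Homeomorphisms.} Without smoothness the threshold is two. M.~Rees \cite{Ree} built a minimal homeomorphism of $\T^2$ with positive entropy, and F.~B\'eguin, S.~Crovisier and F.~Le Roux \cite{BCL} obtained uniquely ergodic ones.

\step{iii. Katok's theory beyond surfaces.} C.~Luo, X.~Ma and D.~Yang \cite{LMY} recently extended Burguet's upper bound on the growth of hyperbolic periodic points to every dimension. For lower bounds, dimension three is the borderline case: by Ruelle's inequality an ergodic measure with positive entropy has at most one zero exponent there. The Main Theorem shows that one zero exponent is enough to lose every proper compact invariant set. In a related direction W.~Lin and X.~Tian \cite{LiT} realize prescribed entropy data in dimension at least three. Their construction places a minimal subshift inside a horseshoe, so that the minimal set is a proper subset of the manifold.

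\step{iv. Circle actions.} Our hypothesis is the one under which A.~Fathi and M.~Herman \cite{FH} built minimal diffeomorphisms, using the method of D.~Anosov and A.~Katok \cite{AK}. They work in the closure of the conjugates of the $R_t$, where a generic element has zero entropy. We keep their way of spreading the orbits of the action, but our approximating maps contain horseshoes.

\step{v. The optimal dimensions.} Together with the known obstructions in low dimension, the Main Theorem gives the following.

\begin{cor}\label{dims}
The least dimension of a closed manifold carrying a minimal $C^\infty$ diffeomorphism with positive topological entropy is three. For $C^\infty$ flows it is four, and there are such flows on $\T^4$ and on $\mathbb S^3\times\mathbb S^1$.
\end{cor}

\step{vi. Total renormalization.} P.~Berger, N.~Gourmelon and M.~Helfter \cite{BGH} proved that a diffeomorphism of $\T\times N$ isotopic to the identity is conjugate to a first return map of a diffeomorphism arbitrarily close to the identity, on a domain met by every orbit. We need a fibered variant which can be inserted in a prescribed interval (Theorem \ref{real}). We prove it in full, but the ideas of that proof are theirs: the realizable maps form a closed set, one passes to its Lie algebra, and one uses vector fields which are contracted by conjugation.

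\step{vii. Open questions.} We make no claim about unique ergodicity, invariant volume or analyticity. Can a minimal diffeomorphism of a three-manifold with positive entropy have one of these properties?

\medskip

Let us describe the strategy. We obtain $f$ as a limit of conjugates of \emph{models}. A model is a periodic map $R_{p/q}$ composed with a diffeomorphism supported in a small box, which acts on the discs transverse to the circles. It acts as a horseshoe map $G$ on some discs and as $G^{-1}$ on others. To make the orbits denser we let them drift along the circles. To keep the entropy we slow the drift down so that $G$, and then $G^{-1}$, are applied a large number $T$ of times.

To continue the induction, the new return map must be the identity for an interval of initial phases. The blocks $G^T$ and $G^{-T}$ should cancel there. The obstacle is that orbits also cross the discs where the map varies between the identity and $G^{\pm1}$, and we have no control on the dynamics in these transitions. We cross them at a fixed speed and undo their effect by a further small perturbation, at a cost in time which does not depend on $T$. For other phases we insert a quarter turn between $G^T$ and $G^{-T}$, so that their entropies add up. Yomdin's semicontinuity theorem then carries the entropy to the limit.

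\section{Slow passages, the abstract framework}

Smooth always means $C^\infty$, and $\T=\R/\Z$. We fix $m\geq2$ and we let $B\subset\R^m$ be the open ball of radius $2$ centered at $0$.

\subsection{Families and loops}
A \emph{family} is a collection $(g_s)$ of diffeomorphisms of $\R^m$, supported in a common compact subset of $B$, such that $(s,x)\mapsto g_s(x)$ is smooth. The norm $\|\cdot\|_r$ is the $C^r$ norm with respect to all the variables. We denote by $\D$ the group of diffeomorphisms joined to the identity by a family $(g_s)_{s\in[0,1]}$.

A \emph{loop} is a family indexed by $\T$. It is \emph{contractible} when it is joined to the constant loop $\Id$ by a family indexed by $\T\times[0,1]$. Loops are composed pointwise. For loops and for vector fields, convergence means $C^\infty$ convergence with supports in a common compact subset of $B$.

\subsection{Passages and their outputs}

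\begin{defi}
A passage is a triple $(\beta,t,g)$, where the speed $\beta:\R\to\,]0,+\infty[$ is smooth and bounded, the clock $t$ is a primitive of $1/\beta$, and $g=(g_s)_{s\in\R}$ is a family equal to $\Id$ outside a compact interval $I$. We then say that it is supported in $I$. Its $r$-size is $\|\beta\|_r+\|g-\Id\|_r$. Its output is the loop
$$Q_\tau=\cdots\circ g_{s_1}\circ g_{s_0}\circ g_{s_{-1}}\circ\cdots,\qquad s_k=t^{-1}(\tau+k).$$
\end{defi}

Consider the skew product $(s,x)\mapsto(\phi(s),g_s(x))$, where $\phi$ is the time-one map of $\beta\partial_s$. Then $Q_\tau$ is the total effect on $x$ of crossing $I$ with phase $\tau$.

\begin{lemma}\label{glue}
Let $r\geq1$ and let $I_1<\dots<I_k$ be disjoint compact intervals. There is a constant $C$ with the following property. For any speeds $\beta_1,\dots,\beta_k$ there is a speed $\beta$, equal to $\beta_i$ on $I_i$, such that $\|\beta\|_r\leq C\max_i\|\beta_i\|_r$ and such that the integrals of $1/\beta$ over the $k-1$ gaps take arbitrary prescribed values, provided these are large enough.
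\end{lemma}

\begin{proof}
Fix a partition of unity $(\chi_i)$ on $\R$, locally constant near infinity, with $\chi_i=1$ on $I_i$. In the $j$-th gap fix a bump function $\zeta_j$ with values in $[0,1]$, equal to $1$ on some interval. Put
$$\beta=\Big(1-\sum_j\lambda_j\zeta_j\Big)\sum_i\chi_i\beta_i,\qquad \lambda_j\in[0,1[.$$
The integral of $1/\beta$ over the $j$-th gap is a continuous function of $\lambda_j$ alone, and it tends to infinity as $\lambda_j\to1$.
\end{proof}

In particular, passages $(\beta_i,t_i,g^i)$ supported in the $I_i$, with outputs $Q^i$, can be \emph{concatenated}. We choose the gap times so that some primitive $t$ of $1/\beta$ satisfies $t-t_i\in\Z$ on each $I_i$, and we let $g=g^i$ on $I_i$ and $g=\Id$ elsewhere. The output is $Q^k\cdots Q^1$, and the $r$-size is at most a constant times the largest $r$-size of the pieces.

The following result is proved in Section \ref{secreal}.

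\begin{theo}\label{real}
Let $Q$ be a contractible loop. For every compact interval $I$ with nonempty interior, every $r\geq1$ and every $\epsilon>0$, the loop $Q$ is the output of a passage supported in $I$ with $r$-size at most $\epsilon$.
\end{theo}

\subsection{Affine horseshoes}
We regard the square $[-1,1]^2$ as a subset of $\R^2\times\{0\}\subset\R^m$. We call $G\in\D$ an \emph{$N$-horseshoe} when the square contains $N$ disjoint rectangles $I\times[-1,1]$, each of which is sent by $G$ onto a rectangle $[-1,1]\times I'$ of the square by a map of the form $(x_1,x_2)\mapsto(ax_1+b,cx_2+d)$. Here $I$ and $I'$ are nontrivial compact intervals. We fix $\Psi\in\D$ which acts on the square as the rotation of angle $\pi/2$.

\begin{lemma}\label{horse}
For every $N\geq2$ there is an $N$-horseshoe. If $G$ is an $N$-horseshoe and $G'$ an $N'$-horseshoe, then:
\begin{enumerate}[(i)]
\item $G'G$ is an $NN'$-horseshoe,
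\item $\Psi^{-1}G^{-1}\Psi$ is an $N$-horseshoe,
\item $\htop(G|_{\overline B})\geq\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Thicken $N$ disjoint vertical rectangles and $N$ disjoint horizontal ones into boxes of $B$. Since $m\geq2$, orientation preserving affine maps between these boxes extend to an element of $\D$. This gives the existence.

For (i), each horizontal rectangle of $G$ crosses each vertical rectangle of $G'$. The preimage by $G$ of the intersection is a vertical rectangle, which $G'G$ sends onto a horizontal one. For (ii), the map $G^{-1}$ sends $N$ disjoint horizontal rectangles onto vertical ones, and $\Psi$ exchanges the two directions. Finally every finite itinerary through the $N$ rectangles is realized, as in (i). So the maximal invariant set in their union factors onto the full shift on $N$ symbols, which gives (iii).
\end{proof}

\section{Models and their renormalization}

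Let $M$ and $(R_t)$ be as in the Main Theorem, with $\dim M=m+1$. After dividing the circle by a finite subgroup we may assume that the action is effective. It has finitely many isotropy groups, and we let $\ell$ be a common multiple of their orders. We identify an invariant neighborhood of a free orbit with $\T\times\R^m$, in such a way that $R_t(s,x)=(s+t,x)$. A loop $F$ then defines a diffeomorphism $\widehat F$ of $M$, given by $\widehat F(s,x)=(s,F_s(x))$ on $\T\times\R^m$ and by the identity elsewhere.

\begin{defi}
Let $p/q$ be an irreducible fraction with $q$ coprime to $\ell$, and let $G\in\D$. A model of type $(p/q,G)$ is a diffeomorphism $\m=R_{p/q}\circ\widehat F$, where the loop $F$ satisfies:
\begin{itemize}
\item $F_s=\Id$ outside a compact subset of $]0,1/q[$,
\item there are $0<s^+<s^0<s^-<1/q$ such that $F_s=G$ near $s^+$, $F_s=\Id$ near $s^0$, and $F_s=G^{-1}$ near $s^-$.
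\end{itemize}
\end{defi}

The map $\m^q$ acts as $G$ on $\{s^+\}\times\overline B$. Hence, when $G$ is an $N$-horseshoe,
\begin{equation}\label{ent}
\htop(\m)\geq\frac{\log N}{q}.
\end{equation}
We will also use the set
$$\Omega_q:=\big(M\setminus(\T\times\overline B)\big)\cup\big(\{k/q,\ k\in\Z\}\times\overline B\big),$$
near which $\m$ coincides with $R_{p/q}$. The inductive step of the construction is the following lemma, proved in Section \ref{seckey}.

\begin{lemma}[Renormalization Lemma]\label{key}
Let $\m$ be a model of type $(p/q,G)$, let $\mathcal V$ be a neighborhood of $\m$ in $\Diff^\infty(M)$, and let $A\in\D$. Let $U,U'\subset M$ be nonempty open sets with $U\cap\Omega_q\neq\emptyset$.

Then there is an integer $\bar q$ such that, for every large enough multiple $T$ of $\ell$, there are a diffeomorphism $H$ of $M$ and a model $\m'$ of type $(p'/q',G')$ satisfying:
\begin{enumerate}[(i)]
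\item $q'=\bar q+2qT$ and $G'=A\Psi^{-1}G^{-T}\Psi G^{T}$,
\item $H\m'H^{-1}\in\mathcal V$,
\item every forward orbit of $H\m'H^{-1}$ meets $U$,
\item $H(\Omega_{q'})$ meets $U'$.
\end{enumerate}
\end{lemma}

We deduce the results of the Introduction from it. We use the following theorem of Y.~Yomdin \cite{Yom} (see also \cite{New}): \emph{on a closed manifold, $f\mapsto\htop(f)$ is upper semicontinuous for the $C^\infty$ topology}.

\begin{proof}[Proof of the Main Theorem]
The main point is the following claim.

\begin{Claim}
Let $f_0$ be smoothly conjugate to a model of type $(p_0/q_0,G_0)$, where $G_0$ is an $N_0$-horseshoe, and let $0<c<\frac{\log N_0}{q_0}$. Then every neighborhood of $f_0$ in $\Diff^\infty(M)$ contains a minimal diffeomorphism $f$ with $\htop(f)\geq c$.
\end{Claim}

Fix a complete metric for the topology of $\Diff^\infty(M)$. Let $(U_j)_{j\geq0}$ be a basis of nonempty open subsets of $M$, with $U_0=M$. Let $\mathcal V_0$ be an open neighborhood of $f_0$ contained in the given one. We build diffeomorphisms $f_j=H_j\m_jH_j^{-1}$ and open sets $\mathcal V_j\ni f_j$ such that:
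\begin{enumerate}[(a)]
\item $\m_j$ is a model of type $(p_j/q_j,G_j)$, where $G_j$ is an $N_j$-horseshoe and $\log N_j>cq_j$,
\item $H_j(\Omega_{q_j})$ meets $U_j$,
\item for $j\geq1$, the set $\mathcal V_j$ has diameter at most $2^{-j}$, its closure lies in $\mathcal V_{j-1}$, and every forward orbit of every element of $\mathcal V_j$ meets $U_{j-1}$.
\end{enumerate}

These properties hold for $j=0$. Assume them for $j$, and apply Lemma \ref{key} to $\m_j$ with
$$A=\Id,\quad \mathcal V=H_j^{-1}\mathcal V_jH_j,\quad U=H_j^{-1}(U_j),\quad U'=H_j^{-1}(U_{j+1}).$$
By Lemma \ref{horse} the map $G'=(\Psi^{-1}G_j^{-1}\Psi)^TG_j^T$ is an $N_j^{2T}$-horseshoe, and
$$\frac{\log N_j^{2T}}{q'}=\frac{2T\log N_j}{\bar q+2q_jT}\xrightarrow[T\to\infty]{}\frac{\log N_j}{q_j}>c.$$
For large $T$ we thus get (a) and (b) with $\m_{j+1}=\m'$ and $H_{j+1}=H_jH$. By compactness, finitely many of the open sets $f_{j+1}^{-k}(U_j)$, $k\geq0$, cover $M$. This persists under small perturbations of $f_{j+1}$, so a small enough $\mathcal V_{j+1}$ satisfies (c).

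The sequence $(f_j)$ converges to a diffeomorphism $f$ which belongs to every $\mathcal V_j$. It is minimal by (c). By (a) and (\ref{ent}) we have $\htop(f_j)>c$ for all $j$, and Yomdin's theorem gives $\htop(f)\geq c$. This proves the Claim.

To obtain large entropy, take an $N$-horseshoe $G$ with $N$ large. Let $F$ be a loop which follows an isotopy from $\Id$ to $G$ and back, and then an isotopy from $\Id$ to $G^{-1}$ and back, with pauses. This gives a model $f_0$ of type $(0/1,G)$ which is isotopic to the identity, and we apply the Claim to it.

To approximate $R_t$, note that the fractions $p/q$ with $q$ coprime to $\ell$ are dense, and that $R_{p/q}$ is a model of type $(p/q,\Id)$. Apply Lemma \ref{key} to it with $U=U'=M$ and with a $2$-horseshoe $A$. We get $f_0$ arbitrarily close to $R_{p/q}$ and conjugate to a model of type $(p'/q',A)$, and we apply the Claim again.

In both cases $f$ is isotopic to the identity when it is close enough to $f_0$, since the isotopy class is open.
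\end{proof}

\begin{proof}[Proof of Corollary \ref{dims}]
Circle diffeomorphisms have zero entropy, and smooth surface diffeomorphisms with positive entropy have periodic points \cite{Kat}. Flows on surfaces have zero entropy \cite{You}. Nonsingular smooth flows with positive entropy on closed three-manifolds have closed orbits \cite{Kat,LS}. Conversely, the suspension of the diffeomorphism $f$ of the Main Theorem is a minimal flow with positive entropy. It lives on $M\times\mathbb S^1$ because $f$ is isotopic to the identity.
\end{proof}

\section{Realization of loops}\label{secreal}

We prove Theorem \ref{real}. Let $\mathcal P$ be the set of loops which satisfy its conclusion for all $I$, $r$ and $\epsilon$. By concatenation, $\mathcal P$ is stable under composition.

\step{1. Constant loops.} Let $A\in\D$. Take a family $(A_s)_{s\in\R}$ which is equal to $\Id$ on the left, and to $A$ on the right, of a compact interval contained in the interior of $I$. With a constant speed $\beta$, let $g_s=A_{s+\beta}A_s^{-1}$. The output telescopes to $A$. For small $\beta$ this passage is supported in $I$, and its $r$-size tends to $0$ with $\beta$. Hence $\D\subset\mathcal P$.

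\step{2. Loops close to the identity.} Fix $I$, $r$ and $\epsilon$. Take a constant speed $\beta\leq\epsilon/2$ with $3\beta<|I|$, and the clock $t$ which vanishes at the midpoint of $I$. Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $]-\infty,0]$ and $\chi=1$ on $[1,+\infty[$. For a loop $E$ which is $C^1$ close to the identity we put
$$\Gamma_\tau=\Id+\chi(\tau)(E_\tau-\Id),\qquad g_s=\Gamma_{t(s)+1}\circ\Gamma_{t(s)}^{-1}.$$
We have $g_s=\Id$ when $|t(s)|\geq1$, and the output is $E$. Since $\beta$ is fixed, the $r$-size is at most $\epsilon$ as soon as $\|E-\Id\|_r$ is small enough. This yields the following criterion:
\begin{equation}\label{crit}
\text{if } Q=Q'_kE_kQ''_k \text{ with } Q'_k,Q''_k\in\mathcal P \text{ and } E_k\to\Id, \text{ then } Q\in\mathcal P.
\end{equation}
Indeed, choose three disjoint subintervals of $I$. They determine the constant of Lemma \ref{glue}, hence the size allowed for each piece. For some large $k$ the loop $E_k$ is realized with this size in the middle subinterval. We then realize $Q''_k$ in the left one and $Q'_k$ in the right one, and we concatenate.

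In particular $\mathcal P$ is closed under limits: if $Q_k\to Q$ with $Q_k\in\mathcal P$, write $Q=(QQ_k^{-1})Q_k$.

\step{3. A space of vector fields.} Consider smooth maps $X:\T\times\R^m\to\R^m$ with compact support in $\T\times B$, seen as vector fields on $\R^m$ depending on $\tau\in\T$. Their flows $\exp(\lambda X)$ are loops. Let $\mathfrak p$ be the set of those $X$ such that $\exp(\lambda X)\in\mathcal P$ for all $\lambda\in\R$.

The set $\mathfrak p$ is closed under limits. It is a vector space, by the Trotter formula
$$\exp(X+Y)=\lim_k\big(\exp(X/k)\exp(Y/k)\big)^k,$$
where the convergence is $C^\infty$ and the supports stay in a fixed compact set. By Step 1, it is invariant under push-forward by $\D$.

Let $\mathfrak i$ be the space of compactly supported vector fields $V$ on $B$ such that $a(\tau)V(x)$ belongs to $\mathfrak p$ for every smooth $a:\T\to\R$. It is also closed under limits and $\D$-invariant. Differentiating $\exp(\lambda W)_*V$ at $\lambda=0$, we get
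\begin{equation}\label{ideal}
[V,W]\in\mathfrak i\quad\text{for all } V\in\mathfrak i \text{ and all } W \text{ with compact support in } B.
\end{equation}

\step{4. A contracted vector field.} We show that $\mathfrak i\neq\{0\}$. Use affine coordinates $(x_1,x')$ in which $B$ contains $[-1,2]^m$. The function
$$y(x_1)=e^{1/(1-x_1)}-e^{1/x_1}$$
is a diffeomorphism from $]0,1[$ to $\R$. The coefficient $1/y'$ of the field $\partial_y$ is flat at $0$ and at $1$, so $\partial_y$ extends smoothly by zero. Up to flat functions, the coefficient $y/y'$ of $y\partial_y$ is equal to $-x_1^2$ near $0$ and to $(1-x_1)^2$ near $1$. So $y\partial_y$ extends to a smooth field supported in $]-1,2[$, which vanishes at $0$ and $1$.

Let $\chi\neq0$ and $\tilde\chi$ be bump functions of $x'$ supported in $]0,1[^{m-1}$, with $\tilde\chi=1$ on the support of $\chi$. Put
$$V=\chi(x')\,\partial_y,\qquad A_k=\exp\big(-k\,\tilde\chi(x')\,y\partial_y\big)\in\D.$$
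On the support of $V$ the map $A_k$ acts by $y\mapsto e^{-k}y$, hence $(A_k)_*V=e^{-k}V$. For every smooth $a:\T\to\R$ we obtain
$$\exp(aV)=A_k^{-1}\circ\exp(e^{-k}aV)\circ A_k.$$
The middle factor tends to the identity, so $\exp(aV)\in\mathcal P$ by (\ref{crit}). Therefore $V\in\mathfrak i$.

\step{5. Conclusion.} The group $\D$ is transitive on $B$. Hence every point of $B$ has a chart in which some element of $\mathfrak i$ is equal to $\partial_1$. Let $\varphi$ be a smooth function supported in this chart. By (\ref{ideal}) and the identity $[\partial_1,\frac12x_1^2\partial_1]=x_1\partial_1$, another element of $\mathfrak i$ is equal to $x_1\partial_1$ near the support of $\varphi$. Using (\ref{ideal}) again, we find that $\mathfrak i$ contains
$$[\partial_1,x_1\varphi\,\partial_i]-[x_1\partial_1,\varphi\,\partial_i]=(1+\delta_{1i})\,\varphi\,\partial_i\qquad(1\leq i\leq m).$$
By a partition of unity, $\mathfrak i$ contains every compactly supported vector field on $B$. Expanding in Fourier series with respect to $\tau$, we conclude that $\mathfrak p$ contains every $X$.

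Finally a contractible loop $Q$ is the time-one map of a nonautonomous field $(X_\lambda)_{\lambda\in[0,1]}$ of this kind. Thus
$$Q=\lim_k\ \exp\big(X_{(k-1)/k}/k\big)\cdots\exp\big(X_{1/k}/k\big)\exp\big(X_0/k\big)$$
belongs to $\mathcal P$. This proves Theorem \ref{real}.\qed

\section{Proof of the Renormalization Lemma}\label{seckey}

Let $\m=R_{p/q}\circ\widehat F$ and $\mathcal V,A,U,U'$ be as in Lemma \ref{key}. We choose successively a conjugacy $\Xi$, an order of differentiability $r$, a small number $\epsilon$, and the large integer $T$. The letter $C$ denotes constants which do not depend on $\epsilon$ or $T$. Three technical lemmas are left to the Appendices.

\step{1. Spreading the circles.} This step is the argument of \cite{FH}, carried out away from the support of $\widehat F$. Since $q$ is coprime to $\ell$, the group $\Z_q$ generated by $R_{1/q}$ acts freely. So $M/\Z_q$ is a manifold, on which $(R_t)$ induces a nonsingular flow.

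Let $J\subset\,]0,1/q[$ be a compact interval outside which $F_s=\Id$, and let $K$ be the image of the box $J\times\overline B$ in $M/\Z_q$. Its complement is connected, and it contains no whole orbit. Since $U$ meets $\Omega_q$, it contains a small open ball whose translates under $\Z_q$ are pairwise disjoint and whose image avoids $K$.

By Lemma \ref{discs} there are finitely many disjoint discs in the complement of $K$ which meet every orbit, one of them being the image of $\{0\}\times\overline B$. Moreover an isotopy supported outside $K$ carries them into the image of the small ball. Let $\Xi$ be the end of the lift of this isotopy to $M$. It commutes with $\Z_q$, and it is the identity on $J\times\overline B$. Hence $\Xi$ commutes with $\m$.

Each disc has a lift contained in $\Xi^{-1}(U)$. Let $\Sigma$ be the union of these lifts. The circles of the action are $\Z_q$-invariant, so each of them meets $\Sigma$. Also $\Sigma$ contains $\{s_*\}\times\overline B$ for some $s_*\in\T$. Call \emph{$\delta$-arc} a set of the form $\{R_tz,\ |t|\leq\delta\}$. By compactness we may fix $\delta>0$ such that
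\begin{equation}\label{arcs}
\begin{split}
&\Xi^{-1}(U) \text{ contains the $\delta$-arcs centered on } \Sigma,\\
&\Xi^{-1}(U') \text{ contains some $\delta$-arc.}
\end{split}
\end{equation}
Finally we fix $r\geq1$ such that $\Xi\tilde f\,\Xi^{-1}\in\mathcal V$ for every smooth diffeomorphism $\tilde f$ which is close enough to $\m$ in the $C^r$ topology.

\step{2. Delaying the two halves of the model.} Since $F_s=\Id$ near $0$, $s^0$ and $1/q$, there are disjoint nontrivial compact intervals
$$I_0<I_1<J^+<I_2<J^-<I_3<I_4$$
with the following properties. The interiors of $I_0$ and $I_4$ contain $0$ and $1/q$ respectively, the interior of $J^\pm$ contains $s^\pm$, and $F_s=\Id$ for $s\in[0,1/q]$ outside $J^+\cup J^-$. Let $F^\pm$ be the family on $\R$ which is equal to $F$ on $J^\pm$ and to $\Id$ elsewhere.

Fix $\rho>0$ such that $K^\pm:=[s^\pm-\rho,s^\pm+\rho]$ lies in $J^\pm$ and $F_s=G^{\pm1}$ on $K^\pm$. Let $0<\epsilon<\rho/2$. We regard $F^\pm$ as a passage with constant speed $\epsilon$ and clock $s/\epsilon$. Let $k^\pm$ be the integer part of $s^\pm/\epsilon$. For $\tau\in[-1,1]$ we split the output as $S^\pm_\tau P^\pm_\tau$, where
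$$P^\pm_\tau=\prod_{k\leq k^\pm}F^\pm_{\epsilon(\tau+k)},\qquad S^\pm_\tau=\prod_{k>k^\pm}F^\pm_{\epsilon(\tau+k)},$$
and larger indices stand on the left. The cut is made at the point $\epsilon(\tau+k^\pm)$, which lies in $K^\pm$.

Suppose now that the speed is modified inside $K^\pm$, in such a way that the time needed to cross $K^\pm$ increases by an integer $T$. The points visited outside $K^\pm$ do not change, and $T$ more points are visited inside. So the output becomes
\begin{equation}\label{delay}
S^\pm_\tau\,G^{\pm T}\,P^\pm_\tau\qquad(\tau\in[-1,1]).
\end{equation}
The essential point is that the families $P^\pm$ and $S^\pm$ do not depend on $T$.

\step{3. Undoing the transitions.} To four phases $\tau_0$ we attach the following triples of elements of $\D$:
$$(A_1,A_2,A_3)=\begin{cases}(\Id,\ \Id,\ \Id)&\text{for }\tau_0=0\text{ and }\tau_0=1/2,\\
(\Id,\ \Psi,\ A\Psi^{-1})&\text{for }\tau_0=1/4,\\
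(\Psi A^{-1},\ \Psi^{-1},\ \Id)&\text{for }\tau_0=3/4.\end{cases}$$
There are contractible loops $L^1,L^2,L^3$ such that, for $\tau$ near each of these $\tau_0$,
\begin{equation}\label{germs}
L^1_\tau=(P^+_\tau)^{-1}A_1,\qquad L^2_\tau=(P^-_\tau)^{-1}A_2(S^+_\tau)^{-1},\qquad L^3_\tau=A_3(S^-_\tau)^{-1}.
\end{equation}
Indeed, a germ at $\tau_0$ of a family in $\D$ can be written as $\Gamma_{\tau,1}$ for a family $(\Gamma_{\tau,\lambda})_{\lambda\in[0,1]}$ with $\Gamma_{\tau,0}=\Id$: first bring $\tau$ to $\tau_0$, then use an isotopy. If $\chi$ is a narrow bump function equal to $1$ near $\tau_0$, then $\Gamma_{\tau,\chi(\tau)}$ is a contractible loop with this germ, and it is trivial away from $\tau_0$.

By Theorem \ref{real}, the loop $L^i$ is the output of a passage supported in $I_i$ with $r$-size at most $\epsilon$. We concatenate these three passages with $F^+$, with $F^-$, and with trivial passages of speed $\epsilon$ on $I_0$ and $I_4$. We obtain a passage $(\beta,t,g)$ such that $t(0)=0$, $\beta=\epsilon$ on $I_0\cup J^+\cup J^-\cup I_4$, and
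\begin{equation}\label{small}
\|\beta\|_r\leq C\epsilon,\qquad \|g-F\|_r\leq\epsilon\ \text{ on }[0,1/q].
\end{equation}

The time spent in the last gap, between $I_3$ and $I_4$, has no influence on the output. Using Lemma \ref{glue} we choose it larger than $3$, and such that $t(1/q)=\bar q/q$ for an integer $\bar q$ satisfying
$$p\bar q\equiv-1\pmod q,\qquad \bar q\equiv1\pmod\ell.$$
Such integers exist and may be taken arbitrarily large, because $p$ and $\ell$ are coprime to $q$. From now on $\beta$ denotes the $1/q$-periodic extension of $\beta|_{[0,1/q]}$, which is smooth. We also view $g$ as a loop on $\T$, equal to $\Id$ outside $]0,1/q[$.

\step{4. The drift on $M$.} We use two cut-off functions which do not depend on $\epsilon$.
\begin{itemize}
\item The function $\omega:\R\to[0,1]$ is $1/q$-periodic, it is equal to $1$ on $[0,1/q]\setminus(K^+\cup K^-)$, it vanishes near $s^\pm$, and $\omega(s^++u)=\omega(s^-+u)$ for $|u|\leq\rho$.
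\item The function $\psi$ is $\psi_0^{2r}$, where $\psi_0:\R^m\to[0,1]$ is smooth, compactly supported and equal to $1$ on $\overline B$.
\end{itemize}
For $0<\mu\leq\min\beta$ we put
\begin{equation}\label{speed}
\begin{gathered}
v(s,x)=\mu+\omega(s)\psi(x)\big(\beta(s)-\mu\big),\\
\Lambda(x)=\int_0^{1/q}\frac{ds}{v(s,x)},\qquad w(s,x)=\frac{\Lambda(x)}{\Lambda(0)}\,v(s,x).
\end{gathered}
\end{equation}

For $x\in\overline B$ the speed $w=v$ does not depend on $x$. On $[0,1/q]$ it is equal to $\beta$ outside $K^+\cup K^-$, and it increases the crossing times of $K^+$ and of $K^-$ by the same amount. This amount is a continuous decreasing function of $\mu$, which tends to infinity as $\mu\to0$. For every large multiple $T$ of $\ell$ we choose $\mu$ so that it is equal to $T$. Then $\mu\to0$ as $T\to\infty$, and
$$\int_0^{1/q}\frac{ds}{w(s,x)}=\Lambda(0)=\frac{q'}{q}\quad\text{for all }x\in\R^m,\qquad\text{where }q':=\bar q+2qT.$$

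Where $\psi(x)=0$, the function $w$ does not depend on $s$, so it is equal to $1/q'$. We extend it to $M$ by this constant. Let $(\phi^\lambda)$ be the flow obtained by multiplying the generator of $(R_t)$ by $w$. By Lemma \ref{estim} and (\ref{small}), when $\epsilon$ is small,
\begin{equation}\label{wsmall}
\|w\|_r\leq C(\epsilon+\sqrt\mu).
\end{equation}

This flow is conjugate to a rescaling of the circle action. Indeed, define $\eta$ by
$$\eta^{-1}(s,x)=\Big(\frac1{q'}\int_0^s\frac{du}{w(u,x)},\ x\Big)$$
on $\T\times\R^m$, and by the identity elsewhere. It is a diffeomorphism of $M$ which preserves each circle and commutes with $R_{1/q}$, and we have $\phi^\lambda=\eta R_{\lambda/q'}\eta^{-1}$.

\step{5. The new map and its model.} The number $p':=(pq'+1)/q$ is an integer, and $p'q-pq'=1$. So the fraction $p'/q'=p/q+1/(qq')$ is irreducible. Moreover $q'\equiv1\pmod\ell$. We define
$$\tilde f:=\eta R_{p'/q'}\eta^{-1}\circ\widehat g=R_{p/q}\circ\phi^{1/q}\circ\widehat g.$$
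By (\ref{small}) and (\ref{wsmall}), if $\epsilon$ is small enough and then $T$ is large enough, we have
\begin{equation}\label{close}
\Xi\tilde f\,\Xi^{-1}\in\mathcal V\qquad\text{and}\qquad \sup w<\delta.
\end{equation}
We fix such an $\epsilon$. This fixes $\bar q$, independently of $T$.

On $\T\times\overline B$ the map $\eta$ acts only on the first coordinate. Hence
$$\eta^{-1}\tilde f\eta=R_{p'/q'}\circ\widehat\gamma,$$
where $\gamma$ is the loop $g$ read in the coordinate $u=\frac1{q'}\int_0^s d\sigma/w(\sigma,0)$. By our choice of the last gap, $\gamma_u=\Id$ outside a compact subset of $]0,1/q-3/q']$.

Let $Q$ be the output of $\gamma$, considered as a passage on $\R$ with speed $1/q'$ and clock $q'u$. It is the output of the passage of Step 3 after the two delays. These delays are integers, so they do not change the phases at which the pieces are crossed. By (\ref{delay}) and (\ref{germs}), for $\tau$ near each of the four phases,
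$$Q_\tau=L^3_\tau\,\big(S^-_\tau G^{-T}P^-_\tau\big)\,L^2_\tau\,\big(S^+_\tau G^{T}P^+_\tau\big)\,L^1_\tau=A_3G^{-T}A_2G^TA_1.$$
With $G'=A\Psi^{-1}G^{-T}\Psi G^T$, this reads
$$Q_\tau=\Id\text{ near }0\text{ and }\tfrac12,\qquad Q_\tau=G'\text{ near }\tfrac14,\qquad Q_\tau=(G')^{-1}\text{ near }\tfrac34.$$

Let $F'$ be the loop defined by $F'_u=Q_{q'u}$ for $u\in[0,1/q']$ and $F'_u=\Id$ elsewhere. Then $\m':=R_{p'/q'}\circ\widehat{F'}$ is a model of type $(p'/q',G')$. By Lemma \ref{gauge} there is a loop $\Theta$ such that $R_{p'/q'}\circ\widehat\gamma=\widehat\Theta\,\m'\,\widehat\Theta^{-1}$. With
$$H:=\Xi\circ\eta\circ\widehat\Theta$$
we get $H\m'H^{-1}=\Xi\tilde f\,\Xi^{-1}$. This proves items (i) and (ii).

\step{6. Density.} By (\ref{close}), the periodic map $\phi^1=\eta R_{1/q'}\eta^{-1}$ moves each point forward along its circle by less than $\delta$. So each of its orbits meets every $\delta$-arc of the circle which contains it. The map $\eta R_{p'/q'}\eta^{-1}$ has the same orbits as $\phi^1$.

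Outside $\T\times\overline B$ the map $\tilde f$ coincides with $\eta R_{p'/q'}\eta^{-1}$, and every circle meets $\Sigma$. By (\ref{arcs}), every forward orbit of $\tilde f$ in this invariant region meets $\Xi^{-1}(U)$.

On $\T\times\overline B$ the first coordinate evolves under $\tilde f$ as it does under $\eta R_{p'/q'}\eta^{-1}$, whatever the second coordinate is. So every forward orbit enters $[s_*-\delta,s_*+\delta]\times\overline B$, which lies in $\Xi^{-1}(U)$. This proves (iii).

Finally $\widehat\Theta$ preserves $\Omega_{q'}$. The set $\eta(\Omega_{q'})$ meets every circle and is $\phi^1$-invariant, so it meets every $\delta$-arc. By (\ref{arcs}) it meets $\Xi^{-1}(U')$. This proves (iv) and completes the proof of Lemma \ref{key}.\qed

\begin{rem}
The families $P^\pm$ and $S^\pm$ are not loops. For instance $P^+_{\tau+1}=GP^+_\tau$. This is why we prescribe the cancellations only near four phases. Between these phases we know nothing about $Q$. At the next step this part of $Q$ belongs to the transitions, which are again undone by Theorem \ref{real}.
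\end{rem}

\appendix

\section{Transverse discs}

\begin{lemma}\label{discs}
Consider a smooth nonsingular flow on a closed manifold $N$ with $\dim N\geq2$. Let $K\subset N$ be a compact set with connected complement, which contains no whole orbit. Let $\Delta_0\subset N\setminus K$ be an embedded closed disc of codimension one, transverse to the flow.

Then $\Delta_0$ belongs to a finite collection of disjoint such discs in $N\setminus K$ whose union meets every orbit. Moreover, for every nonempty open set $O\subset N\setminus K$, some isotopy with compact support in $N\setminus K$ carries this union into $O$.
\end{lemma}

\begin{proof}
By compactness there are finitely many flow boxes $\Delta\times[-1,1]$ in $N\setminus K$ such that every orbit crosses one of them, and each of them lies in a slightly larger flow box in $N\setminus K$. We start from $\Delta_0$ and treat these boxes one after the other.

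The discs already chosen meet each segment $\{y\}\times[-1,1]$ in a finite set. So for each $y\in\Delta$ there are a small closed disc $\Delta_y$ around $y$ and an open set of heights $a$ for which $\Delta_y\times\{a\}$ avoids them. We cover $\Delta$ by finitely many $\Delta_y$, and we add them to the collection at pairwise distinct such heights. This proves the first assertion.

The manifold $N\setminus K$ is connected and has dimension at least two. Hence some compactly supported isotopy moves the centers of the discs into $O$. It also moves small neighborhoods of the centers into $O$. We precede it by an isotopy, supported near the discs, which shrinks each disc into such a neighborhood.
\end{proof}

\section{Size of the drift}

\begin{lemma}\label{estim}
Let $w$ be defined by (\ref{speed}), with $\|\beta\|_r\leq1$ and $0<\mu\leq\min\beta$. Then
$$\|w\|_r\leq C\big(\|\beta\|_r+\sqrt\mu\big),$$
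where $C$ depends only on $r$, $q$, $\omega$ and $\psi_0$.
\end{lemma}

\begin{proof}
We write $\partial_x^j$ for any partial derivative of order $j\leq r$ in $x$. Since $\psi=\psi_0^{2r}$, we have $|\partial_x^j\psi|\leq C\psi^{1-j/2r}$. Put $\theta=\max(\psi,\mu)$ and $a=\omega(\beta-\mu)$, so that $0\leq a\leq1$ and $v=\mu+a\psi$. For $1\leq j\leq r$,
$$|\partial_x^jv|\leq Ca\,\psi^{1-j/2r}\leq Cv\,\theta^{-j/2r}.$$
The last inequality follows from $a\psi\leq v$ when $\psi\geq\mu$, and from $\mu\leq v$ when $\psi\leq\mu$. Consequently $|\partial_x^j(1/v)|\leq C\theta^{-j/2r}/v$. Integrating in $s$, we get $|\partial_x^j\Lambda|\leq C\theta^{-j/2r}\Lambda$.

Now $\Lambda\leq1/(q\mu)$, whereas $\Lambda(0)\geq c/\mu$, where $c>0$ is the measure of $\{\omega=0\}\cap[0,1/q]$. Therefore
$$\big|\partial_x^j\Lambda/\Lambda(0)\big|\leq C\theta^{-j/2r}\qquad(0\leq j\leq r).$$
On the other hand $|\partial_s^i\partial_x^kv|\leq C\|\beta\|_r\,\theta^{1-k/2r}+\mu$ for $i+k\leq r$. By the Leibniz rule, each derivative of $w$ of order at most $r$ is bounded by a sum of terms
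$$C\big(\|\beta\|_r\,\theta^{1-k/2r}+\mu\big)\,\theta^{-j/2r},\qquad j+k\leq r.$$
Since $\mu\leq\theta\leq1$, each of them is at most $C(\|\beta\|_r+\sqrt\mu)$.
\end{proof}

\section{Gathering a cocycle in one interval}

\begin{lemma}\label{gauge}
Assume that $p'q-pq'=1$ and $q'>3q$, and put $\alpha=p'/q'$. Let $\gamma$ be a loop equal to $\Id$ outside a compact subset of $]0,1/q-3/q']$. Let $Q$ be its output for the speed $1/q'$ and the clock $q'u$, and assume that $Q_\tau=\Id$ near $\tau=0$. Let $F'_u=Q_{q'u}$ for $u\in[0,1/q']$, and $F'_u=\Id$ elsewhere. Then there is a loop $\Theta$ such that
\begin{equation}\label{cohom}
\Theta_{u+\alpha}\,F'_u=\gamma_u\,\Theta_u\qquad\text{for all }u\in\T.
\end{equation}
In other words $\widehat\Theta\circ R_\alpha\circ\widehat{F'}=R_\alpha\circ\widehat\gamma\circ\widehat\Theta$.
\end{lemma}

\begin{proof}
Write $b=1/q'$. We first regard $\gamma$ and $F'$ as families on $\R$ which are trivial outside $[0,1/q]$, and we put
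$$\Pi_u=\gamma_{u-b}\,\gamma_{u-2b}\cdots,\qquad \Pi'_u=F'_{u-b}\,F'_{u-2b}\cdots,\qquad E_u=\Pi_u(\Pi'_u)^{-1}.$$
We have $\Pi_{u+b}=\gamma_u\Pi_u$ and $\Pi'_{u+b}=F'_u\Pi'_u$, so that
\begin{equation}\label{line}
E_{u+b}\,F'_u=\gamma_u\,E_u\qquad(u\in\R).
\end{equation}
Both $\Pi_u$ and $\Pi'_u$ are equal to $\Id$ on a neighborhood of $]-\infty,b]$, and to $Q_{q'u}$ for $u\geq1/q-2b$. Hence $E_u=\Id$ on these two sets.

Let $W=[0,1/q-b]$. Since $\alpha=p/q+b/q$, the arc $W+i\alpha$ lies in $[ip/q,(ip+1)/q[$ for $0\leq i<q$. So these $q$ arcs are disjoint in $\T$. For $u\in W$ we define
$$\Theta_u=E_u,\qquad \Theta_{u+i\alpha}=E_{u+b}\quad(1\leq i<q),$$
and we let $\Theta=\Id$ outside the arcs. This is a smooth loop, because $E_u$ and $E_{u+b}$ are trivial near both ends of $W$. Note that $\Theta_u=E_u$ on all of $[0,1/q]$, and that $q\alpha\equiv b\pmod1$. Consequently $\Theta_{u+i\alpha}=E_{u+b}$ for $u\in W$ and $1\leq i\leq q$.

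On $W$, the relation (\ref{cohom}) is now (\ref{line}). On $W+i\alpha$ with $1\leq i<q$, both $F'$ and $\gamma$ are trivial and $\Theta_{u+\alpha}=\Theta_u$. Finally, if $u$ lies outside the arcs, then $u+\alpha$ lies outside the arcs or in $[0,b[$, and all four factors of (\ref{cohom}) are trivial.
\end{proof}

\end{document}
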